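\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{babel}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{Reconstruction for a Truncated Signature:\\ Linearization at Quasi-polynomial Cost}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The finite form of the reconstruction problem for the signature asks for an
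explicit and simple path whose first $N$ levels are prescribed. We show that
this nonlinear problem reduces to a linear one at the price of a factor
$N^{\log_{2}N+O(1)}$ in the number of segments, in every dimension. The key
result is that a fixed concatenation of that many rescaled and reversed copies
of any rough path has the same signature as its chord up to level $N$. In
particular, there are Trotter product formulas of order $N$ with
quasi-polynomially many factors, whereas the classical ones have exponentially
many. We deduce a universal right inverse of the truncated signature map whose
segments are affine functions of the log-signature and whose size is optimal up
to a quasi-polynomial factor. For polynomial rough paths, $\exp(O(\log^{2}N))$
segments suffice.
\end{abstract}

\smallskip
\noindent$\mathrm{MSC\ 2020:}$ 60L10 (primary), 60L20, 17B01, 65L05 (secondary)

\smallskip
\noindent$\mathrm{Keywords:}$ Rough paths; Truncated signature; Reconstruction; Product formulas

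\section{Introduction}

The signature of a path is the series of its iterated integrals. It goes back
to K.T. Chen \cite{Chen1957}, and through the work of T. Lyons \cite{Lyons1998}
it became the basic object of rough path theory. B. Hambly and T. Lyons
\cite{HL2010} showed that it determines a path of bounded variation up to
tree-like equivalence, and H. Boedihardjo, X. Geng, T. Lyons and D. Yang
\cite{BGLY2016} extended this to weakly geometric rough paths.

Hambly and Lyons also asked how a path can be effectively reconstructed from
its signature, and they named numerical analysis as a field in which an answer
would matter. T. Lyons and W. Xu \cite{LX2017,LX2018} treated piecewise linear
and continuously differentiable paths. X. Geng \cite{Geng2017} gave a
reconstruction that applies to every tree-reduced weakly geometric rough path.
His procedure uses all levels of the signature and infinitely many tests. In
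the last section of \cite{Geng2017} he leaves open the study of finite schemes,
possibly on classes of paths fixed in advance. Much of the subsequent work, for
instance \cite{Medwed2026}, concerns what can be read from the tail of the
signature.

When only $N$ levels are given, the path is no longer unique, and there are two
things one may ask for. The first is an approximation of the unknown
trajectory. The second is a path which reproduces the data exactly and is as
simple as possible. We study the second problem. It arises whenever a signature
has to be turned back into a driving signal, as in cubature on Wiener space
\cite{LV2004,KCF2026} and in splitting methods \cite{FRS2024}, and its
algebraic geometry is the subject of \cite{AFS2019}. Our simple paths are the
\textit{axis paths}, made of finitely many segments parallel to the coordinate
axes. Along such a path a differential equation is solved by running one vector
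field at a time. Chow's theorem guarantees that a solution exists. The
questions are how to write it down and how many segments it needs.

These questions are already difficult for the signature of a straight line. An
axis path with the same signature as the diagonal of the unit square up to
level $N$ is the same thing as an identity
\begin{equation}
e^{\alpha_{1}tA}e^{\beta_{1}tB}\cdots e^{\alpha_{m}tA}e^{\beta_{m}tB}
=e^{t(A+B)}+O(t^{N+1})\label{eq: product formula}
\end{equation}
in non-commuting variables $A,B$, that is, a \textit{product formula} of order
$N$. The real coefficients must satisfy exponentially many polynomial
equations. The recursions of M. Suzuki \cite{Suzuki1990,Suzuki1991} and H.
Yoshida \cite{Yoshida1990} raise the order by two and multiply $m$ by three or
five, so that at best $m\approx3^{N/2}$. Shorter formulas have been found
numerically for particular orders (see the survey \cite{BCM2024}), but we know
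of no earlier bound for general $N$ that is less than exponential. This growth
is responsible for the overhead $\exp(O(\sqrt{\log(1/\delta)}))$ of product
formulas in the simulation of quantum systems to accuracy $\delta$
\cite{BACS2007,CSTWZ2021}.

We replace the exponential by the quasi-polynomial quantity
\[
q_{N}:=N^{\log_{2}N+5},
\]
and we show that the same quantity governs the general finite reconstruction
problem. Our results are the following.

(1) There is an explicit way of concatenating at most $q_{N}$ rescaled and
reversed copies of a path, the same for all rough paths in all dimensions, such
that the result has the signature of the chord up to level $N$. With
$\exp(O(\log^{2}N))$ copies, the total length can be kept within any fixed
factor $1+\varepsilon$ of the original one (Theorem \ref{thm: straightening}).
Hence (\ref{eq: product formula}) holds with $m\leqslant q_{N}+1$, and the
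overhead above becomes $\exp(O((\log\log(1/\delta))^{2}))$ (Corollaries
\ref{cor: sum} and \ref{cor: simulation}).

(2) Up to a quasi-polynomial factor, the least number of segments needed to
reconstruct $g$ equals a quantity defined by a \textit{linear} condition on
$\log g$ (Theorem \ref{thm: linearization}).

(3) Every truncated signature $g$ over $\R^{d}$ is reproduced by an explicit
axis path with at most $4d^{N}q_{N}$ segments, which are affine functions of
$\log g$. Almost every $g$ needs at least $d^{N}/N$ segments (Theorem
\ref{thm: universal}).

(4) On each class of polynomial rough paths there is such an affine formula
with only $\exp(O(\log^{2}N))$ segments. If the rough path itself is given, then
paths of this size with the exact signature can be chosen to converge to it in
$p$-variation (Theorem \ref{thm: polynomial}).

The proof of (1) doubles the level at each step. It starts from the known fact
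that the errors of a method of order $k$ behave linearly up to order about
$2k$. This fact has been used to double the order by extrapolation
\cite{BCR1999} and by randomization \cite{CBH2024}. The outcome there is a
linear combination or a mixture of products, which is not a path and cannot be
fed back into the same procedure. Our contribution is to achieve the doubling
with a single path. The resulting recursion has the same shape as that of M.
Dud\'{\i}k and L. Schulman \cite{DS2003}, who used the pigeonhole principle to
find two words of length $\exp(O(\log^{2}N))$ with the same subsequences of
length $N$.

Section 2 fixes the notation. Section 3 describes the idea of the construction
and the objects it uses. Section 4 contains two elementary results on moments.
The straight line is treated in Section 5 and general signatures in Section 6.
Section 7 discusses the scope of the results.

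\section{Generalities on Truncated Signatures and Axis Paths}

We refer to \cite{FV2010,Reutenauer1993} for the facts recalled in this
section.

Let $d\geqslant2$ and let $e_{1},\dots,e_{d}$ be the canonical basis of
$\R^{d}$. We write $T^{(N)}(\R^{d})$ for the tensor algebra truncated above
degree $N$, and we omit the sign $\otimes$. For a word $I=(i_{1},\dots,i_{n})$
put
\[
|I|=n,\qquad e_{I}=e_{i_{1}}\cdots e_{i_{n}},\qquad
[I]=\ad_{e_{i_{1}}}\cdots\ad_{e_{i_{n-1}}}e_{i_{n}}.
\]
Let $\g^{N}=\g_{1}\oplus\cdots\oplus\g_{N}$ be the Lie algebra generated by
$\R^{d}$ in $T^{(N)}(\R^{d})$, graded by degree, and let $G^{N}=\exp\g^{N}$. We
write $\Ad_{g}Z=gZg^{-1}$. Dynkin's formula states that
\begin{equation}
\ell=\sum_{1\leqslant|I|\leqslant N}\frac{\ell^{I}}{|I|}\,[I]
\qquad\text{for every }\ell=\sum_{I}\ell^{I}e_{I}\in\g^{N},\label{eq: Dynkin}
\end{equation}
and Witt's formula states that $\sum_{n\mid N}n\dim\g_{n}=d^{N}$. For $c\in\R$,
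the \textit{dilation} $\delta_{c}$ is the algebra endomorphism that multiplies
the component of degree $n$ by $c^{n}$.

The truncated signature $S_{N}(x)\in G^{N}$ of a continuous path $x$ of bounded
variation is the sum of its iterated integrals of degree at most $N$. If
$\sqcup$ denotes concatenation and $x^{-1}$ denotes $x$ run backwards, then
\[
S_{N}(x\sqcup y)=S_{N}(x)S_{N}(y),\quad S_{N}(x^{-1})=S_{N}(x)^{-1},\quad
S_{N}(cx)=\delta_{c}S_{N}(x).
\]
A segment with increment $v$ has signature $e^{v}$.

A weakly geometric $p$-rough path is a continuous path $\mathbf{X}$ in
$G^{\lfloor p\rfloor}$, starting at $1$, which is at finite distance from the
constant path in the metric
\[
d_{p}(\mathbf{X},\mathbf{Y})=\max_{1\leqslant i\leqslant\lfloor p\rfloor}
\sup_{(t_{l})}\Big(\sum_{l}\big|X_{t_{l-1},t_{l}}^{i}-Y_{t_{l-1},t_{l}}^{i}\big|^{p/i}\Big)^{i/p}.
\]
Here $X_{s,t}^{i}$ is the component of degree $i$ of
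$\mathbf{X}_{s}^{-1}\mathbf{X}_{t}$, and $(t_{l})$ runs over the partitions of
$[0,1]$. By Lyons' extension theorem, $\mathbf{X}$ has a unique lift to $G^{N}$
with finite $p$-variation for each $N\geqslant\lfloor p\rfloor$. The end point
of this lift is $S_{N}(\mathbf{X})$, and the three rules above remain valid.
Thus the data of our problem are always an element of $G^{N}$, whatever the
roughness.

\begin{defn}
An \textit{axis path with $m$ segments} consists of a pattern of directions
$(i_{1},\dots,i_{m})$ and a vector $\xi\in\R^{m}$. It is the concatenation of
the segments $\xi_{1}e_{i_{1}},\dots,\xi_{m}e_{i_{m}}$, and we denote it by
$\xi$. Zero entries and repeated directions are allowed. For $g\in G^{N}$, let
$m_{N}(g)$ be the least number of segments of an axis path $\xi$ with
$S_{N}(\xi)=g$.
\end{defn}

\begin{example}
\label{ex: lower bounds}For each $m$, the signatures of axis paths with $m$
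segments form the images of finitely many polynomial maps $\R^{m}\to G^{N}$.
Hence almost every $g\in G^{N}$ satisfies
\[
m_{N}(g)\geqslant\dim\g^{N}\geqslant d^{N}/N,
\]
where the second inequality follows from Witt's formula. This count says
nothing about a particular element such as $e^{e_{1}+e_{2}}$. In that element
the alternating word $1212\cdots$ of length $N$ has a nonzero coefficient,
while its coefficient vanishes for every axis path with fewer than $N$
segments. Together with \cite{Yoshida1990}, this gives
$N\leqslant m_{N}(e^{e_{1}+e_{2}})\leqslant C\,3^{N/2}$.
\end{example}

\section{Main Idea of the Reconstruction}

Suppose that a path $x$ with increment $v$ has the same signature as its chord
up to level $k$. Its defect then consists of Lie elements of degree larger than
$k$, and such elements commute up to level $2k+1$. Therefore, if we concatenate
rescaled and reversed copies of $x$, the defect of the result depends linearly
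on the defect of $x$ up to that level. Each copy contributes through two
numbers only, namely its scale and its position along the chord. This leaves
$O(k^{2})$ linear conditions to be met, however large the Lie algebra may be.

Linear conditions of this kind are usually met by attaching real weights to the
copies. We cannot do so, since a path can only be traversed a whole number of
times. We get round this in two steps. First we write the defect as a sum of
small loops. Loops can be inserted at any scale without moving the rest of the
path. Then we imitate each real weight by $O(k)$ loops, each traversed once,
whose scales are the roots of an explicit polynomial. The level passes from $k$
to $2k+1$ at the cost of $O(k^{2})$ copies, and $\log_{2}N$ such steps reach
level $N$.

The following definition describes the concatenations that we use.

\begin{defn}
A \textit{scheme} is a finite sequence
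$\s=((c_{1},\sigma_{1}),\dots,(c_{q},\sigma_{q}))$ with $c_{j}\in\R$ and
$\sigma_{j}\in\{1,-1\}$. Its \textit{size} is $q$ and its \textit{weight} is
$\sum_{j}|c_{j}|$. It acts on paths and on elements of $G^{N}$ by
\[
\s[x]=(c_{1}x)^{\sigma_{1}}\sqcup\cdots\sqcup(c_{q}x)^{\sigma_{q}},\qquad
\s[g]=(\delta_{c_{1}}g)^{\sigma_{1}}\cdots(\delta_{c_{q}}g)^{\sigma_{q}}.
\]
We say that $\s$ \textit{straightens at level $N$} if $\s[g]=e^{v}$ for every
$d$ and every $g\in G^{N}$, where $v$ is the first level of $g$.
\end{defn}

We have $S_{N}(\s[x])=\s[S_{N}(x)]$, and the length of $\s[x]$ is the length of
$x$ times the weight of $\s$. The composition $g\mapsto\s[\s'[g]]$ of two
schemes is again given by a scheme, and both sizes and weights multiply. A
scheme that straightens at level $N$ satisfies $\sum_{j}\sigma_{j}c_{j}=1$, as
one sees at the first level.

A straightening scheme turns a product of exponentials into the exponential of
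the sum. This is what links it to general signatures. Consider an axis path
$\xi$ with pattern $(i_{1},\dots,i_{m})$, and let $h_{j}\in G^{N}$ be the
signature of its first $j-1$ segments. The right-trivialized differential of
the signature with respect to the vector $\xi$ is the linear map
\begin{equation}
\mathcal{D}_{\xi}:\R^{m}\to\g^{N},\qquad
\mathcal{D}_{\xi}a=\sum_{j=1}^{m}a_{j}\Ad_{h_{j}}e_{i_{j}}.\label{eq: differential}
\end{equation}
The exponential of each term is the signature of an axis path, so straightening
will allow us to exponentiate the whole sum.

\begin{defn}
A \textit{frame} is an axis path $\xi$ with $S_{N}(\xi)=1$. For
$\ell\in\g^{N}$, let $r_{N}(\ell)$ be the least number of segments of a frame
$\xi$ such that $\ell$ lies in the image of $\mathcal{D}_{\xi}$.
\end{defn}

When frames are concatenated, the images of their differentials add up. Hence
\begin{equation}
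r_{N}\Big(\sum_{i}a_{i}\ell_{i}\Big)\leqslant\sum_{i}r_{N}(\ell_{i})
\qquad\text{for all }a_{i}\in\R.\label{eq: subadditive}
\end{equation}
We shall compare $m_{N}(g)$ with $r_{N}(\log g)$.

\section{Prescribing Moments by Nodes of Unit Weight}

\subsection{Power Sums}

The next lemma is our substitute for real weights. Prescribing power sums by
perturbing a set of well separated nodes is a familiar device in the theory of
equal-weight quadrature (see \cite{Peled2010}). In our range of exponents the
perturbation is linear and can be written down.

\begin{lem}
\label{lem: power sums}Let $k\geqslant1$, $K=2k+1$ and $\rho>0$. Let
$\mu_{k+1},\dots,\mu_{K}$ be real numbers with $|\mu_{n}|\leqslant\rho^{n}$.
Then there are $x_{1},\dots,x_{K}$ and $y_{1},\dots,y_{K}$ in $[-8\rho,8\rho]$
such that
\[
\sum_{l=1}^{K}x_{l}^{n}-\sum_{l=1}^{K}y_{l}^{n}=\mu_{n},\qquad k<n\leqslant K.
\]
\end{lem}

\begin{proof}
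By scaling we may assume that $\rho=1/8$. Let $T$ be the Chebyshev polynomial of
degree $K$, so that $T(\cos\theta)=\cos K\theta$, and let $y_{1},\dots,y_{K}$ be
its roots. Let $[\,\cdot\,]_{+}$ denote the polynomial part of a Laurent
polynomial, and define
\[
P(z)=T(z)-\sum_{n=k+1}^{K}\frac{\mu_{n}}{n}\,[z^{-n}T(z)]_{+}.
\]
The coefficients of $T$ alternate in sign, so the sum of their absolute values
is $|T(\sqrt{-1})|\leqslant(1+\sqrt{2})^{K}$. For $n>k$ we have $K<2n$, and this
bound is less than $6^{n}$. Therefore, on $[-1,1]$,
\[
|P-T|\leqslant\sum_{n\geqslant2}\frac{1}{n}\Big(\frac{3}{4}\Big)^{n}
=\log4-\frac{3}{4}<1.
\]
Since $T$ takes the values $\pm1$ alternately at $K+1$ points of $[-1,1]$, the
polynomial $P$ has $K$ real roots $x_{1},\dots,x_{K}$ in this interval.

The polynomials $P$ and $T$ have the same leading term. As $z\to\infty$,
\[
\prod_{l=1}^{K}\frac{1-x_{l}/z}{1-y_{l}/z}=\frac{P(z)}{T(z)}
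=1-\sum_{n=k+1}^{K}\frac{\mu_{n}}{n}z^{-n}+O(z^{-K-1}).
\]
The square of the last sum is $O(z^{-2k-2})=O(z^{-K-1})$. The result follows by
taking logarithms and comparing the coefficients of $z^{-n}$.
\end{proof}

\subsection{Interpolation}

For $0\leqslant i\leqslant k$, let $\phi_{i}$ be the Lagrange polynomial of
degree $k$ with $\phi_{i}(j/k)=1$ for $j=i$ and $\phi_{i}(j/k)=0$ for the other
integers $0\leqslant j\leqslant k$.

\begin{lem}
\label{lem: Lagrange}We have $|\phi_{i}|\leqslant2^{k}$ on $[0,1]$.
\end{lem}

\begin{proof}
Let $kt\in[a,a+1]$, where $0\leqslant a<k$ is an integer. The distances from
$kt$ to the integers $0,\dots,k$ are bounded by the numbers $a+1,\dots,1$ and
$1,\dots,k-a$. The product of any $k$ of them is therefore at most
$(a+1)!\,(k-a)!\leqslant k!$. Hence
\[
|\phi_{i}(t)|=\frac{\prod_{j\neq i}|kt-j|}{i!\,(k-i)!}\leqslant\binom{k}{i}\leqslant2^{k}.\qedhere
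\]
\end{proof}

\section{The Reconstruction: Straight Line Case}

\subsection{The Defect as a Sum of Loops}

Fix $k\geqslant1$ and put $K=2k+1$. Let $g\in G^{K}$ have first level $v$, and
assume that $g$ agrees with $e^{v}$ up to level $k$. The subspace
\[
\mathfrak{n}=\g_{k+1}\oplus\cdots\oplus\g_{K}
\]
is an abelian ideal of $\g^{K}$. Let $R_{t}=e^{t\ad_{v}}$, acting on
$\mathfrak{n}$. Since $\ad_{v}^{k+1}$ vanishes on $\mathfrak{n}$, the operator
$R_{t}$ is a polynomial in $t$ of degree at most $k$. Thus
\begin{equation}
R_{t}=\sum_{i=0}^{k}\phi_{i}(t)R_{i/k}.\label{eq: interpolation}
\end{equation}
For $Z\in\mathfrak{n}$ and $t\in\R$ we write $(Z,t)=e^{Z}e^{tv}$. These elements
multiply by the rule
\begin{equation}
(Z,t)(Z',t')=(Z+R_{t}Z',\,t+t').\label{eq: group law}
\end{equation}

By assumption $g=(E,1)$ for some $E\in\mathfrak{n}$, and so
$\delta_{c}g=(\delta_{c}E,c)$. For a positive integer $M$ we obtain
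\begin{equation}
(\delta_{1/M}g)^{M}=(B_{M},1),\qquad
B_{M}=\sum_{j=0}^{M-1}R_{j/M}\,\delta_{1/M}E.\label{eq: base defect}
\end{equation}
We want to cancel $B_{M}$. For this we use the loops
\[
\lambda(c)=(\delta_{c}g)(\delta_{c/2}g)^{-2},\qquad c\in\R,
\]
which go one step forward and two half steps back. By (\ref{eq: group law}),
\begin{equation}
\lambda(c)=(\Lambda(c),0),\qquad
\Lambda(c)=\delta_{c}E-(1+R_{c/2})\,\delta_{c/2}E.\label{eq: loop}
\end{equation}
Since $\lambda(c)=\delta_{c}\lambda(1)$, we have
$\Lambda(c)=\sum_{n=k+1}^{K}c^{n}\Lambda_{n}$ with $\Lambda_{n}\in\g_{n}$
independent of $c$.

The following lemma rests on a dyadic telescoping argument, as in the proof of
Lyons' extension theorem \cite{Lyons1998}.

\begin{lem}
\label{lem: defect}There are rational numbers $\mu_{i,n}$, depending only on
$k$ and $M$, such that
\[
B_{M}=\sum_{i=0}^{k}R_{i/k}\sum_{n=k+1}^{K}\mu_{i,n}\Lambda_{n},\qquad
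|\mu_{i,n}|\leqslant\big(2M^{-k/(k+1)}\big)^{n}.
\]
\end{lem}

\begin{proof}
Grouping the terms of $B_{2M}$ in pairs and using (\ref{eq: loop}), we find
\[
B_{M}-B_{2M}=\sum_{j=0}^{M-1}R_{j/M}\,\Lambda(1/M).
\]
As $E$ has no component of degree one, $B_{M}=O(1/M)$ when $M\to\infty$. Hence,
with $M_{r}=2^{r}M$,
\[
B_{M}=\sum_{r=0}^{\infty}\sum_{j=0}^{M_{r}-1}R_{j/M_{r}}\,\Lambda(1/M_{r}).
\]
Inserting (\ref{eq: interpolation}) gives the stated identity with
\begin{equation}
\mu_{i,n}=\sum_{r=0}^{\infty}M_{r}^{-n}\sum_{j=0}^{M_{r}-1}\phi_{i}(j/M_{r}).\label{eq: mu}
\end{equation}
The inner sum is $M_{r}$ times a polynomial in $1/M_{r}$ with rational
coefficients. So (\ref{eq: mu}) is a finite rational combination of geometric
series, and $\mu_{i,n}$ is rational. Since $n\geqslant k+1\geqslant2$, Lemma
\ref{lem: Lagrange} gives
\[
|\mu_{i,n}|\leqslant2^{k}M^{1-n}\sum_{r=0}^{\infty}2^{r(1-n)}
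\leqslant2^{k+1}M^{1-n}\leqslant\big(2M^{-k/(k+1)}\big)^{n}.\qedhere
\]
\end{proof}

\subsection{The Key Ingredient: Doubling the Level}

\begin{prop}
\label{prop: doubling}Let $k\geqslant1$ and let $M$ be a positive multiple of
$k$. There is a scheme $\mathfrak{d}$, depending only on $k$ and $M$, of size at
most $M+12(k+1)^{2}$ and weight at most
\[
1+128(k+1)^{2}M^{-k/(k+1)},
\]
with the following property. If $N\geqslant2k+1$, $v\in\R^{d}$, and
$g\in G^{N}$ agrees with $e^{v}$ up to level $k$, then $\mathfrak{d}[g]$ agrees
with $e^{v}$ up to level $2k+1$.
\end{prop}

\begin{proof}
Schemes commute with truncation, so we may take $N=K$ and use the notation
above. Put $\rho=2M^{-k/(k+1)}$. For each $0\leqslant i\leqslant k$, Lemmas
\ref{lem: power sums} and \ref{lem: defect} provide numbers
$x_{i,l},y_{i,l}\in[-8\rho,8\rho]$, $1\leqslant l\leqslant K$, such that
\[
\sum_{l=1}^{K}x_{i,l}^{n}-\sum_{l=1}^{K}y_{i,l}^{n}=\mu_{i,n},\qquad k<n\leqslant K.
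\]
These numbers depend only on $k$ and $M$. By (\ref{eq: group law}) and
(\ref{eq: loop}),
\[
C_{i}:=\prod_{l=1}^{K}\lambda(x_{i,l})^{-1}\lambda(y_{i,l})
=\Big(-\sum_{n=k+1}^{K}\mu_{i,n}\Lambda_{n},\ 0\Big).
\]
We insert these loops at equal distances among the $M$ steps of
(\ref{eq: base defect}). That is, we define $\mathfrak{d}$ by
\[
\mathfrak{d}[g]=C_{0}\,(\delta_{1/M}g)^{M/k}\,C_{1}\,(\delta_{1/M}g)^{M/k}
\cdots(\delta_{1/M}g)^{M/k}\,C_{k}.
\]
The loops do not change the second coordinate, and the loop $C_{i}$ is met when
this coordinate equals $i/k$. Thus (\ref{eq: group law}) and Lemma
\ref{lem: defect} give
\[
\mathfrak{d}[g]=\Big(B_{M}-\sum_{i=0}^{k}R_{i/k}\sum_{n=k+1}^{K}\mu_{i,n}\Lambda_{n},\ 1\Big)
=(0,1)=e^{v}.
\]

Besides the $M$ steps of total weight $1$, we have used $2K(k+1)\leqslant4(k+1)^{2}$
loops $\lambda(c)^{\pm1}$. Each of them has size $3$ and weight
$2|c|\leqslant16\rho$. The bounds on the size and the weight follow.
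\end{proof}

\subsection{The Iteration}

We can now prove the main result of this section.

\begin{thm}
\label{thm: straightening}Let $N\geqslant1$.

(1) There is a scheme of size at most $q_{N}=N^{\log_{2}N+5}$ that straightens
at level $N$.

(2) For every $0<\varepsilon\leqslant1$ there is a scheme of weight at most
$1+\varepsilon$ and size at most
\[
q_{N,\varepsilon}:=N^{6\log_{2}N+2\log_{2}(1/\varepsilon)+17}
\]
that straightens at level $N$.

In particular, for every weakly geometric rough path $\mathbf{X}$ in any
dimension, $\s[\mathbf{X}]$ has the same signature as the chord of $\mathbf{X}$
up to level $N$, where $\s$ is either of these schemes.
\end{thm}

\begin{proof}
Let $J=\lfloor\log_{2}N\rfloor$, so that $N':=2^{J+1}-1\geqslant N$. As the
truncation $G^{N'}\to G^{N}$ is onto, it suffices to straighten at level $N'$.
If $J=0$ we take the scheme $((1,1))$. Otherwise put $k_{j}=2^{j}-1$, and note
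that $k_{1}=1$ and $k_{j+1}=2k_{j}+1$. Every $g\in G^{N'}$ agrees up to level
$k_{1}$ with the exponential of its first level. We apply the schemes of
Proposition \ref{prop: doubling} with $k=k_{1},\dots,k_{J}$, one after another.
Their composition straightens at level $k_{J+1}=N'$. It remains to choose $M$
at each step.

(1) Take $M=k_{j}$. The $j$-th scheme has size at most $13\cdot4^{j}$, so the
composition has size at most
\[
13^{J}\,2^{J(J+1)}\leqslant N^{\log_{2}N+1+\log_{2}13}\leqslant q_{N}.
\]

(2) Put $A_{j}=256J4^{j}/\varepsilon\leqslant2^{8}N^{3}/\varepsilon$, and let
$M$ be the least multiple of $k_{j}$ with $M\geqslant A_{j}^{2}$. Then
$M^{k_{j}/(k_{j}+1)}\geqslant A_{j}$. The $j$-th scheme has weight at most
$1+\varepsilon/(2J)$ and size at most
\[
A_{j}^{2}+13\cdot4^{j}\leqslant2A_{j}^{2}\leqslant2^{17}N^{6}\varepsilon^{-2}.
\]
The composition has weight at most $e^{\varepsilon/2}\leqslant1+\varepsilon$ and
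size at most $(2^{17}N^{6}\varepsilon^{-2})^{\log_{2}N}=q_{N,\varepsilon}$.
\end{proof}

\begin{rem}
The construction is explicit. It requires the rational numbers (\ref{eq: mu})
and the roots of the real-rooted polynomials in Lemma \ref{lem: power sums}.
No system of polynomial equations has to be solved.
\end{rem}

\begin{cor}
\label{cor: sum}Let $((c_{j},\sigma_{j}))_{j\leqslant q}$ be a scheme that
straightens at level $N$. Let $X_{1},\dots,X_{r}$ be elements of a real unital
algebra such that every product of more than $N$ factors taken from them is
zero. Then
\begin{equation}
e^{X_{1}+\cdots+X_{r}}=\prod_{j=1}^{q}\big(e^{c_{j}X_{1}}\cdots e^{c_{j}X_{r}}\big)^{\sigma_{j}},\label{eq: sum}
\end{equation}
with the factors in increasing order of $j$. In particular, there is a product
formula of order $N$ for a sum of $r$ terms with at most $rq_{N}$ exponentials,
and $m_{N}(e^{v})\leqslant dq_{N}$ for every $v\in\R^{d}$.
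\end{cor}

\begin{proof}
Apply the scheme to $g=e^{e_{1}}\cdots e^{e_{r}}\in T^{(N)}(\R^{r})$. This gives
(\ref{eq: sum}) for $X_{a}=e_{a}$, which is the product formula. The general
case follows by applying the algebra homomorphism $e_{a}\mapsto X_{a}$. For the
last claim take $X_{a}=v^{a}e_{a}$.
\end{proof}

The bound on the weight turns this identity into an error estimate.

\begin{cor}
\label{cor: simulation}There is an absolute constant $C$ with the following
property. Let $H_{1},\dots,H_{d}$ be bounded self-adjoint operators with sum
$H$, let $t>0$ and $0<\delta\leqslant1/2$, and let $r$ be a positive integer
with $r\geqslant2t\sum_{a}\|H_{a}\|$. Then $e^{-\mathrm{i}tH}$ is within $\delta$,
in operator norm, of a product of at most
\[
d\,r\,\exp\big(C(\log\log(8r/\delta))^{2}\big)
\]
factors of the form $e^{-\mathrm{i}sH_{a}}$ with $s\in\R$.
\end{cor}

\begin{proof}
Put $N=\lceil\log_{2}(2r/\delta)\rceil$ and $\beta=\sum_{a}\|H_{a}\|$. Take the
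scheme of Theorem \ref{thm: straightening} (2) with $\varepsilon=1$, and let
$U(\tau)$ be the right side of (\ref{eq: sum}) with
$X_{a}=-\mathrm{i}\tau H_{a}$, $1\leqslant a\leqslant d$. By the identity in
$T^{(N)}(\R^{d})$, the functions $U(\tau)$ and $e^{-\mathrm{i}\tau H}$ have the
same Taylor polynomial of degree $N$ at zero. All the factors are unitary and
the weight is at most $2$. By the Leibniz rule, the derivatives of order $N+1$
of both functions have norm at most $(2\beta)^{N+1}$ on $\R$. Since
$2\beta t/r\leqslant1$, we obtain
\[
\big\|U(t/r)^{r}-e^{-\mathrm{i}tH}\big\|
\leqslant r\big\|U(t/r)-e^{-\mathrm{i}tH/r}\big\|
\leqslant\frac{2r}{(N+1)!}\leqslant\delta.
\]
The product $U(t/r)^{r}$ has at most $d\,r\,q_{N,1}$ factors.
\end{proof}

\begin{rem}
Quantum algorithms with polylogarithmic dependence on $1/\delta$ are known
\cite{BCCKS2015}, but they use auxiliary registers and controlled operations.
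Corollary \ref{cor: simulation} uses nothing except the evolutions generated by
the individual terms.
\end{rem}

\section{The Reconstruction: General Case}

\subsection{Linearization}

Fix a scheme $((c_{j},\sigma_{j}))_{j\leqslant q}$ of size $q\leqslant q_{N}$
that straightens at level $N$. Let $\xi$ be a frame with $m$ segments. For
$a\in\R^{m}$, the vector $\xi+a$ defines an axis path with the same pattern as
$\xi$. We put
\begin{equation}
\Gamma(\xi,a)=(\xi+c_{1}a)^{\sigma_{1}}\sqcup\cdots\sqcup(\xi+c_{q}a)^{\sigma_{q}}.\label{eq: Gamma}
\end{equation}
This is an axis path with at most $mq_{N}$ segments. Its pattern does not depend
on $a$, and its segments are affine functions of $a$.

\begin{prop}
\label{prop: exponentiation}For every $a\in\R^{m}$ we have
$S_{N}(\Gamma(\xi,a))=\exp(\mathcal{D}_{\xi}a)$.
\end{prop}

\begin{proof}
In the notation of (\ref{eq: differential}), let
$X_{j}=a_{j}\Ad_{h_{j}}e_{i_{j}}$, and put $h_{m+1}=S_{N}(\xi)=1$. We have
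$e^{cX_{j}}=h_{j}\exp(ca_{j}e_{i_{j}})h_{j}^{-1}$ and
$h_{j}^{-1}h_{j+1}=\exp(\xi_{j}e_{i_{j}})$. Since $h_{1}=h_{m+1}=1$, the product
telescopes to
\[
e^{cX_{1}}\cdots e^{cX_{m}}=\prod_{j=1}^{m}\exp\big((\xi_{j}+ca_{j})e_{i_{j}}\big)=S_{N}(\xi+ca).
\]
Now apply (\ref{eq: sum}).
\end{proof}

Thus, once a frame is fixed, reconstructing $g$ amounts to solving the linear
equation $\mathcal{D}_{\xi}a=\log g$. The next theorem says that every solution
of the nonlinear problem can be replaced by one of this form at
quasi-polynomial cost.

\begin{thm}
\label{thm: linearization}For every $g\in G^{N}$,
\[
\frac{1}{2N^{2}}\,r_{N}(\log g)\leqslant m_{N}(g)\leqslant q_{N}\,r_{N}(\log g).
\]
Consequently, for all $g_{1},\dots,g_{s}\in G^{N}$ and $a_{1},\dots,a_{s}\in\R$,
\[
m_{N}\Big(\exp\sum_{i=1}^{s}a_{i}\log g_{i}\Big)\leqslant2N^{2}q_{N}\sum_{i=1}^{s}m_{N}(g_{i}).
\]
\end{thm}

\begin{proof}
The upper bound is Proposition \ref{prop: exponentiation}. For the lower bound,
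let $\gamma$ be an axis path with $m$ segments and signature $g$, and put
$\ell=\log g$. Let $\mathcal{N}$ be the operator that multiplies $\g_{n}$ by
$n$. We compute the derivative of $c\mapsto(\delta_{c}g)g^{-1}$ at $c=1$ in two
ways, from $\delta_{c}g=S_{N}(c\gamma)$ and from $\delta_{c}g=\exp(\delta_{c}\ell)$.
This gives
\[
\sum_{j=1}^{m}\gamma_{j}\Ad_{h_{j}}e_{i_{j}}=\frac{e^{\ad_{\ell}}-1}{\ad_{\ell}}\,\mathcal{N}\ell,
\]
where the $h_{j}$ are the partial signatures of $\gamma$. On $\g^{N}$ we have
$(1-\Ad_{g})^{N}=0$, so that
\[
\frac{\ad_{\ell}}{e^{\ad_{\ell}}-1}=\sum_{u=0}^{N-1}\frac{(1-\Ad_{g})^{u}}{u+1}.
\]
Hence $\mathcal{N}\ell$ is a linear combination of the elements
$\Ad_{g^{u}h_{j}}e_{i_{j}}$ with $0\leqslant u<N$ and $1\leqslant j\leqslant m$.

Let $\eta$ be the concatenation of $N$ copies of $\gamma$. The elements
$g^{u}h_{j}$ are the partial signatures of $\eta$. For $b=1,\dots,N$, the path
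$(b\eta)\sqcup(b\eta)^{-1}$ is a frame with $2Nm$ segments, and the image of its
differential therefore contains $\delta_{b}\mathcal{N}\ell$. By the Vandermonde
determinant there are real numbers $w_{b}$ with $\sum_{b}w_{b}b^{n}=1/n$ for
$1\leqslant n\leqslant N$. Then $\ell=\sum_{b}w_{b}\delta_{b}\mathcal{N}\ell$,
and (\ref{eq: subadditive}) yields $r_{N}(\ell)\leqslant2N^{2}m$.

The last claim follows from the two bounds and (\ref{eq: subadditive}).
\end{proof}

\subsection{A Universal Formula}

For a word $I=(i_{1},\dots,i_{n})$ put $u_{I}=e^{e_{i_{1}}}\cdots e^{e_{i_{n}}}$,
with $u_{\emptyset}=1$. Consider the rooted tree of all words of length at most
$N$, in which $I$ is joined to $Ii$. We go round this tree in depth-first order.
We take the step $e_{i}$ when passing from $I$ to $Ii$, and the step $-e_{i}$
when returning. This defines a frame $\xi^{*}$ with
$2(d+\cdots+d^{N})\leqslant4d^{N}$ segments. Its partial signature at the vertex
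$I$ is $u_{I}$.

\begin{thm}
\label{thm: universal}There is an explicit linear map $\ell\mapsto a(\ell)$ on
$\g^{N}$ such that
\[
S_{N}\big(\Gamma(\xi^{*},a(\log g))\big)=g\qquad\text{for every }g\in G^{N}.
\]
Thus the truncated signature of every weakly geometric rough path is reproduced
by an axis path with a fixed pattern of at most $4d^{N}q_{N}$ segments, each of
which is an affine function of the log-signature. Almost every $g\in G^{N}$
requires at least $d^{N}/N$ segments.
\end{thm}

\begin{proof}
In $T^{(N-1)}(\R^{d})$ we have
\[
e_{i}=\log e^{e_{i}}=\sum_{n=1}^{N-1}\frac{(-1)^{n-1}}{n}(e^{e_{i}}-1)^{n},
\]
and any product of $N$ or more factors of the form $e^{e_{i}}-1$ vanishes. After
substituting this expression and expanding, every element of $T^{(N-1)}(\R^{d})$
becomes a linear combination of the $u_{I}$ with $|I|<N$, and the coefficients
depend linearly on the element.

Let $\Theta:T^{(N-1)}(\R^{d})\to\operatorname{End}(\g^{N})$ be the algebra
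homomorphism with $\Theta(e_{i})=\ad_{e_{i}}$. It is well defined because a
product of $N$ such operators vanishes on $\g^{N}$, and it satisfies
$\Theta(u_{I})=\Ad_{u_{I}}$. Dynkin's formula (\ref{eq: Dynkin}) reads
\[
\ell=\sum_{i=1}^{d}\Theta(P_{i})e_{i},\qquad
P_{i}=\sum_{|I|<N}\frac{\ell^{Ii}}{|I|+1}\,e_{I}.
\]
Expanding $P_{i}=\sum_{|I|<N}a_{I,i}u_{I}$ as above, we obtain
$\ell=\sum_{I,i}a_{I,i}\Ad_{u_{I}}e_{i}$. Let $a(\ell)$ have the entry $a_{I,i}$
at the step from $I$ to $Ii$, and the entry zero at the returning steps. Then
$\mathcal{D}_{\xi^{*}}a(\ell)=\ell$, and Proposition \ref{prop: exponentiation}
applies. The lower bound was shown in Example \ref{ex: lower bounds}.
\end{proof}

\subsection{Polynomial Rough Paths}

We now restrict the class of paths in advance, and the factor $d^{N}$
disappears.

\begin{defn}
For $n\geqslant1$ and $D\geqslant0$, let $\mathcal{P}_{n,D}$ be the class of
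paths $\mathbf{X}:[0,1]\to G^{n}$ that solve
\[
\dot{\mathbf{X}}_{t}=\mathbf{X}_{t}A(t),\qquad\mathbf{X}_{0}=1,
\]
where the \textit{generator} $A$ is a polynomial of degree at most $D$ with
values in $\g^{n}$.
\end{defn}

These are smooth rough paths in the sense of \cite{BFPP2022}, and they are
weakly geometric $p$-rough paths for $n\leqslant p<n+1$. The case $n=1$ gives
the polynomial curves, and the case $D=0$ gives the pure rough paths
$e^{t\ell}$. For $N\geqslant n$, let $U(s,t)\in G^{N}$ solve
$\partial_{t}U(s,t)=U(s,t)A(t)$ with $U(s,s)=1$. The component of degree $i$ of
$U(s,t)$ is $O(|t-s|^{i/n})$ on $[0,1]^{2}$. By the uniqueness in Lyons'
extension theorem, $S_{N}(\mathbf{X})=U(0,1)$.

\begin{lem}
\label{lem: polynomial}Let $N\geqslant n$, and let $\mathbf{X}\in\mathcal{P}_{n,D}$
have the generator $A(t)=\sum_{1\leqslant|I|\leqslant n}a_{I}(t)[I]$, where the
$a_{I}$ are polynomials of degree at most $D$ with $|a_{I}|\leqslant\alpha$ on
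$[-1,2]$. Then $S_{N}(\mathbf{X})$ is the signature of an axis path with at most
\[
m^{*}:=2n\,(2dN)^{n}\,q_{N(D+1),1}
\]
segments, each of length at most $\max(N,2\alpha)$.
\end{lem}

\begin{proof}
Lagrange interpolation at the integers $-N,\dots,N$ gives
\[
f'(0)=\sum_{0<|j|\leqslant N}b_{j}f(j),\qquad
|b_{j}|=\frac{(N!)^{2}}{|j|\,(N-j)!\,(N+j)!}\leqslant1,
\]
for every polynomial $f$ of degree at most $2N$. Hence
$\ad_{e_{i}}=\sum_{j}b_{j}\Ad_{\exp(je_{i})}$ on $\g^{N}$. Substituting this in
each bracket $[I]$, we obtain
\[
A(t)=\sum_{\kappa=1}^{R}A_{\kappa}(t),\qquad
A_{\kappa}(t)=f_{\kappa}(t)\Ad_{h_{\kappa}}e_{i_{\kappa}},\qquad R\leqslant(2dN)^{n}.
\]
Here $f_{\kappa}$ is a polynomial of degree at most $D$ with
$|f_{\kappa}|\leqslant\alpha$ on $[-1,2]$, and $h_{\kappa}$ is the signature of
an axis path with at most $n-1$ segments of length at most $N$. For
$|\beta|\leqslant2$ and $t\in[-1,2]$, the element $\exp(\beta A_{\kappa}(t))$ is
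therefore the signature of an axis path with fewer than $2n$ segments, each of
length at most $\max(N,2\alpha)$.

To remove the dependence on time we use Suzuki's device of a time-shift
operator \cite{Suzuki1993}. Let $W$ be the space of
$T^{(N)}(\R^{d})$-valued polynomials spanned by the $t^{j}e_{I}$ with
$|I|\leqslant N$ and $0\leqslant j\leqslant|I|D$. Let $\partial=d/dt$, and let
$L_{\kappa}$ be left multiplication by $A_{\kappa}(t)$. These operators preserve
$W$. Give $t^{j}e_{I}$ the height $|I|(D+1)-j$, which lies between $0$ and
$N(D+1)$. Each of the operators raises the height by at least one. So every
product of more than $N(D+1)$ of them is zero.

Put $F_{\tau}=\exp(\tau(L_{1}+\cdots+L_{R}+\partial))1\in W$. Then
$\partial_{\tau}F_{\tau}(t)=A(t)F_{\tau}(t)+\partial_{t}F_{\tau}(t)$. It follows
that $s\mapsto U(0,s)F_{1-s}(s)$ is constant, so that
\[
F_{1}(0)=U(0,1)=S_{N}(\mathbf{X}).
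\]

Now apply (\ref{eq: sum}) to $L_{1},\dots,L_{R},\partial$, using the scheme of
Theorem \ref{thm: straightening} (2) at level $N(D+1)$ with $\varepsilon=1$. Put
$\beta_{j}=\sigma_{j}c_{j}$. For $F\in W$ we have
\[
(e^{\beta L_{\kappa}}F)(t)=\exp(\beta A_{\kappa}(t))F(t),\qquad
(e^{\beta\partial}F)(t)=F(t+\beta).
\]
Reading the operator product from left to right, we see that $F_{1}(0)$ is a
product of at most $Rq_{N(D+1),1}$ factors $\exp(\beta_{j}A_{\kappa}(t))$. In
each of them $t$ is a partial sum of the $\beta_{j}$. Since $\sum\beta_{j}=1$
and $\sum|\beta_{j}|\leqslant2$, these partial sums lie in $[-1/2,3/2]$. The
result follows from the first paragraph.
\end{proof}

\begin{thm}
\label{thm: polynomial}Fix $d$, $n$ and $D$, and let $N\geqslant\max(n,2)$.

(1) There are a frame $\xi$ and a linear map $\ell\mapsto a(\ell)$, depending
only on $d,n,D,N$, such that
\[
S_{N}\big(\Gamma(\xi,a(\log S_{N}(\mathbf{X})))\big)=S_{N}(\mathbf{X})
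\qquad\text{for every }\mathbf{X}\in\mathcal{P}_{n,D}.
\]
These paths have at most $\exp(C\log^{2}N)$ segments, and the map $a$ uses at
most $N^{C}$ coordinates of the log-signature. Here $C$ depends only on $d,n,D$.

(2) Let $\mathbf{X}\in\mathcal{P}_{n,D}$ and $n<p<n+1$. There are parametrized
axis paths $y^{N}$ with $S_{N}(y^{N})=S_{N}(\mathbf{X})$ and at most
$\exp(C'\log^{2}N)$ segments, whose lifts $\mathbf{Y}^{N}$ to $G^{n}$ satisfy
$d_{p}(\mathbf{Y}^{N},\mathbf{X})\to0$ as $N\to\infty$. Here $C'$ depends only
on $\mathbf{X}$ and $p$.
\end{thm}

\begin{proof}
(1) In a fixed basis of $\g^{n}$, the generator has $\nu=(D+1)\dim\g^{n}$
coefficients, and $\log S_{N}(\mathbf{X})$ is a polynomial in them of degree at
most $N$. By Lagrange interpolation, it lies in the span $V$ of its values at
the $(N+1)^{\nu}$ generators whose coefficients belong to $\{0,\dots,N\}$. By
Lemma \ref{lem: polynomial} and Theorem \ref{thm: linearization}, each of these
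values lies in the image of the differential of a frame with at most
$2N^{2}m^{*}$ segments. Let $\xi$ be the concatenation of these frames. Then the
image of $\mathcal{D}_{\xi}$ contains $V$, so there is a linear map $a$ on $V$
with $\mathcal{D}_{\xi}a(\ell)=\ell$. An element of $V$ is determined by a fixed
set of $\dim V\leqslant(N+1)^{\nu}$ of its coordinates, and we may regard $a$ as
a function of these. By Proposition \ref{prop: exponentiation}, the path
$\Gamma(\xi,a(\ell))$ has signature $e^{\ell}$ for all $\ell\in V$. It has at most
$2N^{2}m^{*}(N+1)^{\nu}q_{N}=\exp(O(\log^{2}N))$ segments.

(2) Write the generator as in Lemma \ref{lem: polynomial}, with $\alpha$ as
there. Fix $n<p_{0}<p$, put $L=m^{*}\max(N,2\alpha)$, and let $M$ be the least
integer with
\[
LM^{-1/n}\leqslant M^{-1/p_{0}}.
\]
Then $M=\exp(O(\log^{2}N))$, and $M\to\infty$ as $N\to\infty$. Divide $[0,1]$
into $M$ equal intervals. For the interval $[t_{0},t_{0}+1/M]$ consider the
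generator
\[
\widetilde{A}(t)=\sum_{1\leqslant|I|\leqslant n}M^{|I|/n-1}a_{I}(t_{0}+t/M)\,[I].
\]
Its coefficients are bounded by $\alpha$ on $[-1,2]$, and
$\delta_{M^{-1/n}}\widetilde{A}(t)=M^{-1}A(t_{0}+t/M)$. We apply Lemma
\ref{lem: polynomial} to $\widetilde{A}$ and rescale the resulting path by
$M^{-1/n}$. This gives an axis path with signature $U(t_{0},t_{0}+1/M)$, at most
$m^{*}$ segments and length at most $M^{-1/p_{0}}$. We run it at constant speed
on $[t_{0},t_{0}+1/M]$, and we let $y^{N}$ be the concatenation of these $M$
paths. It has the right signature and at most $Mm^{*}$ segments. Moreover,
$\mathbf{Y}^{N}=\mathbf{X}$ at all points of the grid.

Over a time $\tau$ within one interval of the grid, $y^{N}$ has length at most
$M^{1-1/p_{0}}\tau\leqslant\tau^{1/p_{0}}$. An arbitrary interval $[s,t]$ splits
into at most two such pieces and a middle piece between grid points, on which
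the increments of $\mathbf{Y}^{N}$ and $\mathbf{X}$ coincide. Write $Y$ for
$\mathbf{Y}^{N}$. Multiplying the increments over the three pieces, we find for
$1\leqslant i\leqslant n$ that
\[
|Y_{s,t}^{i}|+|X_{s,t}^{i}|\leqslant C_{1}|t-s|^{i/p_{0}},\qquad
|Y_{s,t}^{i}-X_{s,t}^{i}|\leqslant C_{1}M^{-1/p_{0}},
\]
with $C_{1}$ independent of $N$. The geometric mean of these bounds with
exponents $p_{0}/p$ and $1-p_{0}/p$ gives
\[
|Y_{s,t}^{i}-X_{s,t}^{i}|\leqslant C_{1}M^{1/p-1/p_{0}}|t-s|^{i/p}.
\]
Hence $d_{p}(\mathbf{Y}^{N},\mathbf{X})\leqslant C_{1}M^{1/p-1/p_{0}}\to0$.
\end{proof}

\begin{rem}
Part (1) uses only the truncated signature, and it does not recover the
generator as an intermediate step. Part (2) uses the generator. Its cases
include high order formulas for time-ordered exponentials and for exponentials
of commutators. For the latter, the constructions of \cite{CW2013} use a number
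of factors that grows exponentially with the order.
\end{rem}

\section{Final Remarks}

We end with some comments on the scope of the results.

1. The formulas of Theorem \ref{thm: universal} and Theorem
\ref{thm: polynomial} (1) reproduce the given levels exactly. We do not claim
that their trajectories are close to that of the path which produced the data.
For Theorem \ref{thm: universal} no such claim can hold, because there are
tree-reduced loops of any diameter with trivial signature up to level $N$. To
see the trajectory of a general rough path one needs further information, such
as the full signature used in \cite{Geng2017}.

2. Little is lost by working with axis paths. By Corollary \ref{cor: sum}, any
segment can be replaced by at most $dq_{N}$ axis segments without changing the
first $N$ levels. Hence Theorem \ref{thm: linearization} also determines, up to
a factor $d\exp(O(\log^{2}N))$, the least number of segments of an arbitrary
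piecewise linear path with a given truncated signature.

3. The weight $1+\varepsilon$ in Theorem \ref{thm: straightening} cannot be
replaced by $1$ when $N\geqslant3$. A straightening scheme of weight $1$ would
produce a monotone axis path with the signature of the diagonal. However, the
integral $\int(x^{1}-x^{2})^{2}\,d(x^{1}+x^{2})$ is a linear function of the
third level, and it is positive for such a path and zero for the diagonal. This
is the known necessity of negative steps \cite{Sheng1989,Suzuki1991}. Our
theorem shows that their total length can be made as small as we please.

4. The gain is asymptotic. For the orders used in practice, the classical
product formulas are shorter than ours. For the diagonal we now know that
\[
N\leqslant m_{N}(e^{e_{1}+e_{2}})\leqslant2N^{\log_{2}N+5},
\]
and we have not been able to decide whether the true growth is polynomial. The
proofs of Theorems \ref{thm: linearization} and \ref{thm: universal} use the
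straightening scheme only through its size. A straightening scheme of polynomial
size would therefore make the factor $q_{N}$ in both theorems polynomial.

\end{document}
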